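\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Non-uniqueness of finite energy solutions for the Korteweg system with large data in $\mathrm{bmo}^{-1}(\R^3)$}
\author{Claude}
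\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that finite energy solutions of the three-dimensional Korteweg system with quantum pressure (the quantum Navier-Stokes equations) are not unique. The pressure law is any smooth function, and the capillarity coefficient is equal or close to the viscosity coefficient. There is no external force and no vacuum. The initial data are compactly supported perturbations of a constant state with arbitrarily small energy. They generate a continuum of solutions which are smooth for $t>0$ and satisfy the energy and Bresch-Desjardins identities. These solutions lie in the Koch-Tataru class, so the smallness condition cannot be removed from Haspot's well-posedness theorem in $L^\infty\times\mathrm{bmo}^{-1}$. The proof uses no computer assistance. It turns an instability of shear flows into an unstable discretely self-similar solution of the pressureless system.
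\end{abstract}

\section{Introduction}
In a Korteweg fluid the free energy depends on the gradient of the density, and this produces a capillary stress (see Dunn and Serrin \cite{DS}). When this stress is the quantum pressure and the viscosity is proportional to the density, the equations are:
\begin{equation}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\dv(2\mu\rho D(u))+\n P(\rho)=2\kappa^2\rho\n\Big(\dfrac{\D\sqrt\rho}{\sqrt\rho}\Big).
\end{cases}
\label{NSK}
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$, and $D(u)$ is the symmetric part of $\n u$. The constants $\mu$ and $\kappa$ are positive. We work in $\R^3$, with $\rho\to1$ at infinity.

Global strong solutions of Korteweg models near equilibrium go back to Hattori and Li \cite{HL} and, in critical spaces, to Danchin and Desjardins \cite{DD}. For large data, global weak solutions of (\ref{NSK}) were obtained by J\"ungel \cite{Ju}, Antonelli and Spirito \cite{AS}, Lacroix-Violet and Vasseur \cite{LV}, and in the whole space by Antonelli, Hientzsch and Spirito \cite{AHS}. When $\kappa=\mu$ and $P=\rho^\gamma$ with $1\le\gamma<\frac83$, regular data of any size are now known to give global strong solutions \cite{HMZ,HGL,GHL}. To our knowledge, uniqueness in the energy space has remained open, even in that case.

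The system becomes semilinear in terms of an effective momentum (see \cite{Ju,Ha}). After rescaling $t$, $u$ and $P$ we may assume $\mu=1$. We set
$$\theta=1-\kappa^2/\mu^2,\qquad Z=(q,m)=(\rho-1,\rho u+\n\rho),\qquad Z^\sharp=(\n q,m).$$
The capillary force equals $\kappa^2(\n\D\rho-\dv(\n\rho\otimes\n\rho/\rho))$, so (\ref{NSK}) is equivalent to
\begin{equation}
\p_tZ-\cL Z+\big(0,\dv Q(Z)+\n P(1+q)\big)=0,
\label{Z}
\end{equation}
where
$$\cL Z=(\D q-\dv m,\ \D m-\theta\n\D q),\qquad Q(Z)=\frac{m\otimes m-\theta\,\n q\otimes\n q}{1+q}.$$
For $\theta=0$ this is the barotropic Euler system with artificial viscosity.

We write $x=(x_1,x_2,y)=(x_h,y)$, and we let $O(2)$ act on $x_h$. If $P=0$, then for $\La>1$ and $O\in O(2)$ the system (\ref{Z}) is invariant under
\begin{equation}
(\cD Z)(t,x)=(q,\La O^{-1}m)(\La^2t,\La Ox).
\label{scal}
\end{equation}
We use the same letter $\cD$ for the action on functions of $x$ alone. The norm
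$$\|m\|_{\mathcal E_T}=\sup_{0<t\le T}\sqrt t\,\|m(t)\|_{L^\infty}+\sup_{x,\ 0<t\le T}\Big(t^{-3/2}\int_0^t\int_{B(x,\sqrt t)}|m|^2\Big)^{1/2}$$
of Koch and Tataru \cite{KT} is critical for this scaling, and $\mathrm{bmo}^{-1}$ is the corresponding space of initial data. For $\kappa\le\mu$ put $v_\pm=u+(\mu\pm\sqrt{\mu^2-\kappa^2})\n\ln\rho$. Haspot \cite{Ha} proved local well-posedness, with $\rho^{\pm1}$ bounded and $\rho v_\pm\in\mathcal E_T$, when $\rho_0^{\pm1}\in L^\infty$ and the solenoidal and potential parts of $\rho v_\pm(0)$ are small in $\mathrm{bmo}^{-1}$.

For the incompressible Navier-Stokes equations, uniqueness fails for large critical data. Jia and \v Sver\'ak \cite{JS} proposed to derive this from an unstable self-similar solution. Their program was carried out with a force by Albritton, Bru\'e and Colombo \cite{ABC}, and without force, with computer assistance, by Hou, Wang and Yang \cite{HWY} (see also \cite{CIJP}). Buckmaster, Coiculescu and Li use Floquet theory for a discretely self-similar vortex ring, as reported in \cite{GY}. Constructions based on an infinite sequence of scales are due to Coiculescu and Palasek \cite{CP} in $BMO^{-1}$, and to Hou, Qin, Song and Zhang \cite{HQSZ} in the Leray-Hopf class. For non-uniqueness results on compressible viscous models without capillarity we refer to \cite{LQZZ,Rest}.

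The incompressible results do not transfer to (\ref{NSK}). For bounded densities the pressure is negligible at small scales, so nothing keeps the flow close to an incompressible one. Our aim is to find an instability of the pressureless compressible system itself, and to deduce that uniqueness fails both in the energy space and in the class of \cite{Ha}.

\subsection{Mathematical results}
Let $\Pi(\rho)=\rho\int_1^\rho(P(s)-P(1))s^{-2}ds$ and
$$E(\rho,u)=\int_{\R^3}\Big(\tfrac12\rho|u|^2+\Pi(\rho)+2\kappa^2|\n\sqrt\rho|^2\Big)dx.$$

\begin{theorem}
\label{theo1}
There exists $\theta_0>0$ with the following property. Let $\mu>0$, $|1-\kappa^2/\mu^2|\le\theta_0$ and $P\in C^\infty(0,\infty)$. For every $\delta\in(0,1)$ there exist $T>0$ and initial data satisfying
$$(\rho_0,u_0)=(1,0)\ \mbox{ for }|x|\ge\delta,\qquad \tfrac12\le\rho_0\le\tfrac32,\qquad|\n\rho_0|+|u_0|\le\frac C{|x|},$$
with $C$ independent of $\delta$, for which (\ref{NSK}) has a continuum of distinct solutions on $[0,T]\times\R^3$. Each of them satisfies
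$$(\rho-1,u)\in C([0,T];H^1\times L^2)\cap C^\infty((0,T];H^\infty),$$
\begin{equation}
\tfrac12\le\rho\le\tfrac32,\qquad|\n\rho|+|u|\le\frac{C_\delta}{|x|+\sqrt t},
\label{ptw}
\end{equation}
and, for all $t\in[0,T]$, the energy and Bresch-Desjardins identities
\begin{align*}
&\big[E(\rho,u)\big]_0^t+2\mu\int_0^t\!\!\int\rho|D(u)|^2=0,\\
&\big[E(\rho,u+2\mu\n\ln\rho)\big]_0^t+2\mu\int_0^t\!\!\int\Big(\rho|\n u-D(u)|^2+\frac{P'(\rho)}\rho|\n\rho|^2+\kappa^2\rho|\n^2\ln\rho|^2\Big)=0.
\end{align*}
\end{theorem}

\begin{remark}
The initial energy and Bresch-Desjardins entropy are $O(\delta)$. The theorem includes the case $\kappa=\mu$ and values of $\kappa$ on both sides of it. The number $\theta_0$ comes from a continuity argument and is not explicit. We do not treat the other values of $\kappa/\mu$.
\end{remark}

\begin{corollary}
\label{cor1}
(i) If $0\le1-\kappa^2/\mu^2\le\theta_0$, there are data which satisfy all the hypotheses of \cite[Theorem 1]{Ha} except smallness, and which have infinitely many solutions with $\rho^{\pm1}\in L^\infty$ and $\rho v_\pm\in\mathcal E_T$.

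(ii) If $\kappa=\mu=1$ and $P=\rho^\gamma$ with $1<\gamma<\frac83$, all the solutions of Theorem \ref{theo1} extend to strong solutions without vacuum on $(0,\infty)\times\R^3$.
\end{corollary}

Theorem \ref{theo1} follows from a statement on the pressureless system. For $a\ge0$ let $X_a$ be the space of $z=(q,m)\in C^1\times C^0$ such that
$$\|z\|_a=\sup_xe^{a|x|}(|q|+|z^\sharp|)<\infty.$$
The linearization of (\ref{Z}) with $P=0$ around $\bar Z$ is
\begin{equation}
\p_tz-\cL z+\big(0,\dv(Q'(\bar Z)z)\big)=0,
\label{lin}
\end{equation}
and we denote its propagator by $S(t,s)$.

\begin{theorem}
\label{theo2}
There exists $\theta_0\in(0,\frac14]$ such that, for $|\theta|\le\theta_0$, one can find $\La>1$, $O\in O(2)$ and a solution $\bar Z=(\bar q,\bar m)$ of (\ref{Z}) with $P=0$ on $(0,\infty)\times\R^3$ with the following properties.
\begin{enumerate}
\item[(a)] $\cD\bar Z=\bar Z$, $|\bar q|\le\frac14$, and $|\n^j\bar Z^\sharp|\le C(|x|+\sqrt t)^{-1-j}$ for $j=0,1$. Moreover $\bar q(t)$ and $\bar Z^\sharp(t)$ converge locally uniformly in $\{y\ne0\}$ as $t\to0$.
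\item[(b)] The monodromy operator $M=\cD S(\La,1/\La)$ has an eigenvalue of modulus at least $\La^2$ in $X_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The solution $\bar Z$ is close to a sum of dilated copies of one exact shear flow, called a cell, placed in nearly disjoint slabs. A perturbation enters a cell as a point stress, is amplified, and is seen by the next cell as a point stress again. The amplification exceeds any fixed power of the parameter that measures the size of the cell, and so it beats the loss due to the change of scale. Passing a signal through infinitely many scales is an idea found in \cite{BN,Pa,CP}, and the transfer of stress between scales is the basis of \cite{HQSZ}, the work closest to ours. Our shear instability is caused by the variations of the density. Its scaling at a critical point of the profile is the one found by G\'erard-Varet and Dormy \cite{GD} for the Prandtl equation.
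\end{remark}

\section{Proof of Theorem \ref{theo1} and Corollary \ref{cor1}}
In this section we assume Theorem \ref{theo2}. We follow the scheme of \cite{JS,ABC,HWY}, in discrete time and with the pressure as an additional source.

Let $|\theta|\le\frac14$. The symbol $\cL(\xi)$ is a polynomial matrix with eigenvalues $-\xi\cdot\xi$ and $-(1\pm\sqrt\theta)\xi\cdot\xi$. Hence, for $\xi\in\mathbb C^3$,
\begin{equation}
|e^{\cL(\xi)}|\le Ce^{-c|\re\xi|^2+C|\im\xi|^2},\qquad|e^{-\cL(\xi)}|\le Ce^{C|\xi|^2}.
\label{symb}
\end{equation}
The same is true for the closed second order system satisfied by $z^\sharp$ when $z=e^{t\cL}z_0$. Thus $q(t)$ is obtained from $q_0$ and $m_0$ by convolution with kernels of the form $t^{-3/2}k(x/\sqrt t)$ and $t^{-1}k(x/\sqrt t)$ respectively. Similarly $z^\sharp(t)$ is obtained from $z_0^\sharp$ by a kernel $t^{-3/2}k(x/\sqrt t)$. Each profile $k$ depends continuously on $\theta$ and is $O(e^{-c|x|^2})$, as are all its derivatives. We also note that, if $|\bar q|\le\frac12$,
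\begin{equation}
|Q'(\bar Z)z|\le C\big(|\bar Z^\sharp||z^\sharp|+|\bar Z^\sharp|^2|q|\big).
\label{Qp}
\end{equation}

\subsubsection*{The linear problem}
The operator $M_0=\cD e^{(\La-1/\La)\cL}$ satisfies $\|M_0^j\|\le C\La^j$ on $X_0$. The difference $M-M_0$ is a Duhamel integral whose stress decays like $(1+|x|)^{-1}$, by (a) and (\ref{Qp}). On the image of the unit ball, $q$ and $z^\sharp$ are therefore uniformly H\"older continuous and uniformly small at infinity. So $M-M_0$ is compact, and the spectrum of $M$ in $\{|\lambda|>\La\}$ consists of isolated eigenvalues of finite multiplicity.

Choose $\alpha\in(\frac12,1)$ such that the circle $|\lambda|=\La^{2\alpha}$ does not meet the spectrum. Let $\pi_+$ and $\pi_-$ be the spectral projectors for the exterior and the interior of this circle. They are real, and $\pi_+\ne0$ by (b).

Put $t_j=\La^{-1-2j}$ and $T=t_{j_0}$, with $j_0$ large. Consider (\ref{lin}) on $(0,T]$ with right-hand side $F+(0,\dv G)$, where $F=(F^q,F^m)$. We use the scale invariant quantities
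$$|z|_t=\|q(t)\|_{L^\infty}+\sqrt t\|z^\sharp(t)\|_{L^\infty},\qquad|F,G|_t=t\|F^q(t)\|_{L^\infty}+t^{3/2}\|F^m(t)\|_{L^\infty}+t\|G(t)\|_{L^\infty}.$$
Let $N=\sup_{t\le T}t^{-\alpha}|F,G|_t$. In terms of $z_j=\cD^{-j}(z(t_j))$, the equation becomes $z_{j-1}=Mz_j+g_j$ for $j>j_0$. Here $g_j$ is the contribution of the source on $[t_j,t_{j-1}]$, and $\|g_j\|_0\le CN\La^{-2\alpha j}$. For any real $\mathbf e$ in the range of $\pi_+$, a solution is
$$z_j=M^{j_0-j}\mathbf e+\sum_{i>j}M^{i-j-1}\pi_-g_i-\sum_{j_0<i\le j}M^{i-j-1}\pi_+g_i.$$
The spectral gap bounds both sums by geometric series. With $C$ independent of $j_0$, we get
\begin{equation}
\sup_{t\le T}t^{-\alpha}|z|_t\le C\big(N+T^{-\alpha}\|\mathbf e\|_0\big),\qquad\pi_+z_{j_0}=\mathbf e.
\label{LP}
\end{equation}

\subsubsection*{The fixed point}
Let $\varphi(x)=\varphi_1(x/\delta)$, where $0\le\varphi_1\le1$ is smooth, supported in the unit ball and equal to $1$ near $0$. Then $Z=\varphi\bar Z+z$ solves (\ref{Z}) if $z$ solves the problem above with
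\begin{align*}
F&=[\cL,\varphi]\bar Z+\big(0,\varphi\dv Q(\bar Z)-\dv Q(\varphi\bar Z)\big),\\
G(z)&=Q'(\bar Z)z+Q(\varphi\bar Z)-Q(\varphi\bar Z+z)-\big(P(1+\varphi\bar q+q)-P(1)\big)I.
\end{align*}
By (a), $F$ is bounded and supported in an annulus, so $|F,G(0)|_t\le C_\delta t$. The coefficient $Q'(\bar Z)-Q'(\varphi\bar Z)$ is bounded, since it vanishes near $x=0$. For $|z|_t,|\tilde z|_t\le t^\alpha\le\frac14$ this gives
$$|0,G(z)-G(\tilde z)|_t\le C_\delta(\sqrt t+t^\alpha)|z-\tilde z|_t.$$
Take $T$ small and $\|\mathbf e\|_0\le cT^\alpha$. Since $\alpha<1$, (\ref{LP}) and the contraction principle yield a solution with $|z|_t\le t^\alpha$. Different vectors $\mathbf e$ give different solutions, because $\pi_+z_{j_0}=\mathbf e$. Since $\alpha>\frac12$, we have $\|z(t)\|_0\to0$ as $t\to0$. All these solutions therefore have the same initial datum $\varphi\bar Z(0)$, which has the stated properties.

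It remains to check decay and regularity. We have $(\p_t-\cL)z=F+(0,\dv\tilde G)$, where $|\tilde G|\le C_\delta t^{\alpha-1}$ for $|x|\le1$ and $|\tilde G|\le C(|q|+|z^\sharp|)$ for $|x|\ge1$. Apply Duhamel's formula from $t=0$ and Gronwall's lemma with the weights $\min(e^{|x|},k)$, and let $k\to\infty$. This gives $\|z(t)\|_1\le C_\delta t^{\alpha-1/2}$. The bound (\ref{ptw}) follows, and so does the continuity in $H^1\times L^2$, by dominated convergence.

For $t>0$, the functions $q$ and $Z^\sharp$ belong to $L^2\cap L^\infty$, and the usual bootstrap in the semilinear parabolic system (\ref{Z}) gives $H^\infty$ regularity. The two identities then hold between any two positive times, by the classical integrations by parts. They extend to the initial time by continuity in $H^1\times L^2$ and monotone convergence, the term with $P'$ being bounded. This proves Theorem \ref{theo1}.

\medskip
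We turn to Corollary \ref{cor1}. The momenta $\rho v_\pm(0)$ belong to $L^{3,\infty}\subset BMO^{-1}$, and the Helmholtz projectors are bounded on $L^{3,\infty}$. The bound (\ref{ptw}) gives $\rho v_\pm\in\mathcal E_T$. This proves (i).

Under the assumptions of (ii), \cite[Theorem 1.1]{HGL} states that data with $\rho_0-1\in H^3$, $u_0\in H^2$ and $\inf\rho_0>0$ have a unique global strong solution, whose density is bounded above and below on bounded time intervals. We apply it from the time $T/2$.\hfill$\Box$

\section{Proof of Theorem \ref{theo2}}
We first study the linear system (\ref{lin}) around a class of exact solutions. Throughout this section $|\theta|\le\frac14$ and $K$ is larger than an absolute constant. The letters $c,C$ denote \emph{absolute} constants, also when they occur as exponents. We put
$$r=|y|+\sqrt t,\qquad\omega(r)=\exp\big(-(r/K)^{1/2}-(Kr)^{-1/2}\big).$$

\begin{definition}
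A $K$-cell is a vector field $W=(A,B,0)$ with $B=\re(e^{ix_1-t}b)$, where $A(t,y)$ is real, $b(t,y)$ is complex, both are smooth for $t\ge0$, and
\begin{equation}
\p_tA=\p_y^2A,\qquad\p_tb+iAb=\p_y^2b,
\label{Ab}
\end{equation}
$$|A|+|\p_yA|+e^{-t}(|b|+|\p_yb|)\le K\omega(r).$$
\end{definition}
A cell satisfies $\dv W=0$ and $\p_tW+W\cdot\n W=\D W$. Hence $(0,W)$, which we also denote by $W$, solves (\ref{Z}) for every $\theta$. We have $Q'(W)z=W\otimes m+m\otimes W-qW\otimes W$.

\begin{proposition}
\label{rough}
Let $\tau\ge K^4$, $0\le s\le\tau$ and $0\le a\le2/\sqrt\tau$. Assume that on $[s,\tau]$ we have $|\bar q|\le\frac12$ and $|\bar Z^\sharp|\le CK$, and that $|\bar Z^\sharp|\le t^{-1/2}$ when $t\ge K^4$. Then the solution of (\ref{lin}) with right-hand side $(0,\dv G)$ satisfies
$$\sup_{[s,\tau]}\|z\|_a\le\tau^Ce^{K^C}\big(\|z(s)\|_a+\sup e^{a|x|}|G|\big).$$
\end{proposition}
{\bf Proof:} Suppose that $|\bar Z^\sharp|\le\beta$ and $a\le\beta$ on an interval of length $\ell$. Then $\sup e^{a|x|}(\beta|q|+|z^\sharp|)$ is at most $Ce^{C\beta^2\ell}$ times the sum of its initial value and $\beta^{-1}\sup e^{a|x|}|G|$. Indeed, scaling reduces this to $\beta=1$, where it follows from (\ref{Qp}) and Duhamel's formula on short intervals. We take $\beta=CK$ up to the time $K^4$. After that we take $\beta=2/\sqrt t$ on each of the $O(\log\tau)$ dyadic intervals $[t,2t]$.\hfill$\Box$

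\subsection*{The gain of a cell}
Proposition \ref{rough} applies to any $K$-cell. Let $\delta_0$ be the Dirac mass and $\mathbf d=(0,\ \p_1\delta_0\,e_1-\p_2\delta_0\,e_2)$. Separating the cases $|x|\ge t^{1/4}$ and $|x|\le t^{1/4}$, we find
\begin{equation}
|Q'(W)e^{t\cL}\mathbf d|\le K^C\exp\big(-cK^{-1/2}t^{-1/8}-|x|\big),\qquad0<t\le1.
\label{flat}
\end{equation}
So (\ref{lin}) with $\bar Z=W$ has a solution $z=e^{t\cL}\mathbf d+\tilde z$ with $\tilde z(0)=0$. It satisfies $\|z(t)\|_{1/\sqrt t}\le t^Ce^{K^C}$ for $t\ge K^4$. We define the \emph{gain} of $W$ by
\begin{equation}
\Gamma_\theta(W)=\lim_{t\to\infty}\int(x_2m_1+x_1m_2)\,dx=2\int_0^\infty\!\!\int(Q'(W)z)_{12}\,dx\,dt.
\label{gain}
\end{equation}
For a fixed cell, $\Gamma_\theta(W)$ is continuous in $\theta$. Indeed the kernels are continuous in $\theta$, the Duhamel series for $\tilde z$ converges uniformly on bounded time intervals, and the tail of the integral is uniformly small.

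For $\theta=0$ the gain can be computed from a one-dimensional system. Perturbations of the planar flow $Ae_1$ of the form $(q,m_1)=e^{ix_1-t}\zeta(t,y)$, with $m_2=m_3=0$, obey
\begin{equation}
\p_t\zeta=\p_y^2\zeta-i\mathcal M(A)\zeta,\qquad\mathcal M(A)=\begin{pmatrix}0&1\\-A^2&2A\end{pmatrix}.
\label{zeta}
\end{equation}
Let $\Psi=\Psi[A,b]=(\Psi_1,\Psi_2)$ be the row vector obtained by Duhamel's formula from $t=+\infty$ for
\begin{equation}
\p_t\Psi+\p_y^2\Psi-i\Psi\mathcal M(A)=2e^{-2t}\,\bar b\,(A,-1).
\label{Psi}
\end{equation}
We claim that
\begin{equation}
\Gamma_0(W)=\re\big(i\Psi_2(0,0)\big).
\label{gain0}
\end{equation}
The functions $(\psi_0,\psi_1)=\re(e^{t-ix_1}\Psi)$ and $\psi_2=2\int_t^\infty e^{(\tau-t)\p_y^2}A(\tau)d\tau$ satisfy
\begin{align*}
(\p_t+\D)\psi_0&=A^2\p_1\psi_1+2AB,\\
(\p_t+\D)\psi_1&=-\p_1\psi_0-2A\p_1\psi_1-2B,\\
(\p_t+\D)\psi_2&=-2A.
\end{align*}
For $\theta=0$ the solution with datum $\mathbf d$ has $m_3=0$. The three equations then say that $\int\big(\psi_0q+(x_2+\psi_1)m_1+(x_1+\psi_2)m_2\big)dx$ is constant in time. Its value at $t=0$ is $-\p_1\psi_1(0,0)$. Its limit at infinity is $\Gamma_0(W)$, because the $\psi_j$ decay faster than any power of $t$. This proves (\ref{gain0}).

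\subsection*{An unstable shear flow}
Let $V(Y)=-c_0Ye^{-Y^2/4}$, where $c_0>0$ is such that $V''(\sqrt2)=2$. The point $\sqrt2$ is the unique global minimum of $V$. For $R>0$, the function
$$A_*(t,y)=\frac Rt\,V\Big(\frac y{\sqrt t}\Big)$$
solves the heat equation. With $f=\zeta_2-A_*\zeta_1$, the system (\ref{zeta}) for $A=A_*$ becomes
\begin{equation}
(\p_t+iA_*-\p_y^2)\zeta_1=-if,\qquad(\p_t+iA_*-\p_y^2)f=2\,\p_yA_*\,\p_y\zeta_1.
\label{qf}
\end{equation}

\begin{proposition}
\label{mode}
For $R$ large, (\ref{qf}) has a solution $\zeta_1=t^\sigma F_1(y/\sqrt t)$, $f=t^{\sigma-1}F_2(y/\sqrt t)$ with $\re\sigma\ge c\sqrt R$. The profiles $F_1,F_2$ are analytic Schwartz functions, and $F_2\not\equiv0$.
\end{proposition}
{\bf Proof:} Put $\eta=R^{-1/4}$, $Y=\sqrt2+\eta s$ and $V_\eta(s)=\eta^{-2}(V(Y)-V(\sqrt2))$. We look for
$$\sigma=-iRV(\sqrt2)+\eta^{-2}\lambda,\qquad F_1=e^{-Y^2/8}\phi(s),\qquad F_2=\eta^{-2}e^{-Y^2/8}g(s).$$
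With $H_\eta=-\p_s^2+iV_\eta+\eta^2(Y^2+4)/16$, the equations are
\begin{equation}
(\lambda+H_\eta)\phi+ig=0,\qquad(\lambda+H_\eta-\eta^2)g-2V_\eta'\big(\phi'-\tfrac14\eta Y\phi\big)=0.
\label{eig}
\end{equation}

\emph{The limit problem.} For $\eta=0$ we have $V_0=s^2$, and (\ref{eig}) reduces to $(\lambda+H_0)^2\phi=-4is\phi'$. Setting $\lambda=e^{i\pi/4}\nu$ and $\phi(s)=\Phi(e^{i\pi/8}s)$, we obtain
$$(\nu-\p_s^2+s^2)^2\Phi+4s\Phi'=0.$$
Expand $\Phi=\sum_{j\ \mathrm{even}}a_jh_j$ in normalized Hermite functions. With $\beta_j=2\sqrt{j(j-1)}$, we have $4sh_j'=\beta_jh_{j-2}-2h_j-\beta_{j+2}h_{j+2}$. The equation becomes
$$d_ja_j+\beta_{j+2}a_{j+2}-\beta_ja_{j-2}=0,\qquad d_j=(\nu+2j+1)^2-2.$$
We solve it by a continued fraction, as in \cite{MS}. For $j\ge2$, the ratios $\varrho_j=a_j/a_{j-2}$ must satisfy $\varrho_j=\beta_j/(d_j+\beta_{j+2}\varrho_{j+2})$. For $\nu\in[0,1]$ we have $d_j\ge4j^2$ and $\beta_j\beta_{j+2}/d_j^2\le\frac18$. The right-hand side is thus a contraction on bounded nonnegative sequences. Its fixed point is continuous in $\nu$, and $0<\varrho_j\le\beta_j/d_j\le1/(2j)$.

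The remaining equation, for $j=0$, is
$$(\nu+1)^2-2+\beta_2\varrho_2(\nu)=0.$$
Its left-hand side is at most $-1+\frac8{23}$ at $\nu=0$, and at least $2$ at $\nu=1$. So it has a root $\nu\in(0,1)$.

With $a_0=1$ we have $a_j\le(j!)^{-1/2}$. Cauchy's formula for the generating function of the Hermite polynomials gives $|h_j(s)|\le C2^{-j/2}(j!)^{1/2}e^{2|s|}|e^{-s^2/2}|$ on $\mathbb C$. Therefore $\Phi$ is entire, and $\Phi$ and its derivatives have Gaussian decay on the line $e^{i\pi/8}\R$. We have found a Schwartz solution of the limit problem with $\lambda_0=e^{i\pi/4}\nu$, and $\re\lambda_0>0$.

\emph{Perturbation.} Uniformly for small $\eta\ge0$ we have
$$V_\eta\ge c\min(s^2,\eta^{-2}),\qquad|V_\eta'|^2\le CV_\eta,\qquad|\eta YV_\eta'|\le C.$$
Take $\lambda=\lambda_1=Ce^{i\pi/4}$ with $C$ large. Pair the two expressions in (\ref{eig}) with $\phi$ and with a small multiple of $g$, multiply the sum by $e^{-i\pi/4}$, and take the real part. For $U=(\phi,g)$, the result controls
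$$\int|U'|^2+(1+V_\eta+\eta^2Y^2)|U|^2,$$
since the coupling $V_\eta'\phi'\bar g$ is absorbed by $|\phi'|^2$ and $V_\eta|g|^2$. The Lax-Milgram lemma gives an inverse $T_\eta$ on $L^2$, and $T_0$ is compact.

Let $\eta_k\to0$ and $U_k\rightharpoonup U$ in $L^2$. By Rellich's theorem and the lower bound on $V_\eta$, the sequence $T_{\eta_k}U_k$ is relatively compact in $L^2$. Testing against $C_c^\infty$ shows that its limit is $T_0U$. It follows that $\|T_\eta-T_0\|\to0$. The isolated eigenvalue $(\lambda_1-\lambda_0)^{-1}$ of $T_0$ therefore persists, so (\ref{eig}) has a nonzero $L^2$ solution with $\lambda\to\lambda_0$ as $\eta\to0$.

The coefficients of (\ref{eig}) are analytic and grow at most polynomially, as do their derivatives. Hence $F_1$ and $F_2$ are analytic Schwartz functions. If $g=0$, the second equation makes $\phi$ a multiple of $e^{Y^2/8}$, which is impossible.\hfill$\Box$

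\medskip
We fix $R$ with $\re\sigma\ge10$, and denote this solution by $\zeta_*$, $f_*$. The next proposition shows that the second component of a cell can detect it.

\begin{proposition}
\label{read}
There exist $b_0\in C_c^\infty(\R)$, $c_R>0$ and a sequence $\e\to0$ such that the solution $b_\e$ of $\p_tb+iA_*b=\p_y^2b$ with $b_\e(\e)=b_0$ satisfies
$$\Big|\int_\e^\infty e^{-2t}\int f_*\,\overline{b_\e}\,dy\,dt\Big|\ge c_R.$$
\end{proposition}
{\bf Proof:} We use the backward uniqueness theorem of Escauriaza, Seregin and \v Sver\'ak \cite[Theorem 5.1]{ESS} in the following form. Let $\Theta$ be bounded and smooth on the product of $[0,1]$ and a closed half-space. If $|\p_t\Theta+\D\Theta|$ is bounded by a constant times $|\Theta|$, and $\Theta(0)=0$, then $\Theta\equiv0$.

Solve $\p_t\Theta+\p_y^2\Theta+iA_*\Theta=0$ on $(0,1]\times\R$ with $\Theta(1)=f_*(1)$. The solution is bounded because $A_*$ is real. On $\{y\ge\frac12\}$ all the derivatives of $A_*$ are bounded, so $\Theta$ is smooth up to $t=0$ on $\{y\ge1\}$. Since $F_2$ is analytic and nonzero, $\Theta(0)$ cannot vanish identically there. Choose $b_0\in C_c^\infty(1,\infty)$ with $\int\Theta(0)\overline{b_0}\ne0$.

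Let $g_\e(t)=\int f_*\overline{b_\e}\,dy$. Since $\|b_\e(t)\|_{L^2}\le\|b_0\|_{L^2}$, we have $|g_\e|\le C_Rt^{\re\sigma-3/4}$. The derivative $g_\e'=\int(\p_tf_*+\p_y^2f_*+iA_*f_*)\overline{b_\e}$ is locally bounded on $(0,\infty)$, uniformly in $\e$. So a subsequence of $g_\e$ converges locally uniformly to a continuous function $g$, and $g(1)=\lim\int\Theta(\e)\overline{b_0}\ne0$.

By injectivity of the Laplace transform, $\int_0^\infty e^{-2k^2t}g\,dt\ne0$ for some $k>0$. The substitution $(t,y)\mapsto(t/k^2,y/k)$ preserves the equation for $b$ and multiplies $f_*$ by a constant. After rescaling $b_0$ and the sequence, we may thus take $k=1$. We conclude by dominated convergence.\hfill$\Box$

\subsection*{Cells with large gain}
To turn $A_*$ into a cell we must remove its low frequencies and make it vanish near a plane. We fix a smooth real $2\pi$-periodic function $p$, of mean $1$, which vanishes on $[-1,1]$. We also fix an even cut-off $\chi$ of Gevrey class $2$, equal to $1$ for $|\xi|\le\frac18$ and to $0$ for $|\xi|\ge\frac14$.

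For any $g$, the function $g-p(y)\chi(D)g$ coincides with $g$ for $|y|\le1$, and its spectrum lies in $\{|\xi|\ge\frac18\}$. We shall use the following bounds, which also hold for derivatives and for the one-dimensional heat equation:
\begin{equation}
\begin{aligned}
&\mbox{the kernel of }\chi(D)e^{-s\cL}\mbox{ is }O(e^{-c|x|^{1/2}})&&\mbox{for }0\le s\le1,\\
&\mbox{the kernel of }(1-\chi(4D))e^{t\cL}\mbox{ is }O(e^{-ct-c|x|^{1/2}})&&\mbox{for }t\ge1.
\end{aligned}
\label{gev}
\end{equation}
The first is the decay of the Fourier transform of a Gevrey function. The second is the geometric mean of two bounds: $Ce^{-ct}$, obtained by Fourier inversion, and $Ce^{C\sqrt t-c|x|^{1/2}}$, obtained by convolution with the Gaussian kernel.

\begin{proposition}
\label{cell}
For every $N$ there exist arbitrarily large $K$ and $K$-cells $W$ with $|\Gamma_0(W)|\ge K^N$.
\end{proposition}
{\bf Proof:} Let $\e\to0$ along the sequence of Proposition \ref{read}, with $R$ fixed. We write $\e^\infty$ for a quantity smaller than every power of $\e$.

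\emph{Step 1: an extremal choice.} Call $b$ admissible on $[s,\infty)$, where $s\ge\e$, if it solves the second equation of (\ref{Ab}) and $|b|\le e^{t/4-|y|/2}$ at $t=s$. This bound persists for $t\ge s$, because $|b(t)|\le e^{(t-s)\p_y^2}|b(s)|$.

Suppose that $|A|\le\beta(t)=C_R/t+\e$. Applying Gronwall's lemma to $|\Psi_1|/\beta+|\Psi_2|$, we see that the backward propagator of (\ref{Psi}) from $\tau$ to $t\ge\e$ is dominated pointwise by
\begin{equation}
\big((1+\tau)/\e\big)^{C_R}e^{3\e\tau}e^{(\tau-t)\p_y^2}.
\label{poly}
\end{equation}
In particular, for admissible $b$,
\begin{equation}
|\Psi[A_*,b](t,y)|\le\e^{-C_R}e^{-t-|y|/2}.
\label{loc}
\end{equation}
Let $\cG$ and $\cG_2$ be the suprema of $|\Psi[A_*,b]|$ and $|\Psi_2[A_*,b]|$ over all $s\ge\e$, all admissible $b$ and all points of $[s,\infty)\times\R$. By (\ref{zeta}) and (\ref{Psi}),
$$\int\Psi[A_*,b_\e](\e)\,\zeta_*(\e)\,dy=2\int_\e^\infty e^{-2t}\int f_*\overline{b_\e}\,dy\,dt.$$
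A fixed multiple of $b_\e$ is admissible, and $\|\zeta_*(\e)\|_{L^1}\le C_R\e^{\re\sigma-1/2}$. Proposition \ref{read} therefore gives $\cG\ge\e^{1-\re\sigma}$.

Since $|(\p_t+\p_y^2)\Psi|\le C_R\e^{-2}\cG$, the function $\Psi$ is Lipschitz in $y$ and $\frac12$-H\"older in $t$, with constant $C_R\e^{-2}\cG$. Duhamel's formula for the second component of (\ref{Psi}), over a time $\tau=\e^5$, then gives
$$\tau|\Psi_1|\le2\cG_2+C_R\tau\big(\e^{-1}\cG_2+1+\e^{-2}\tau^{1/2}\cG\big).$$
Hence $\cG_2\ge2\e^6\cG$. So there are $s_*\ge\e$, $y_*$ and an admissible $b^\circ$ on $[s_*,\infty)$ such that
\begin{equation}
|\Psi_2[A_*,b^\circ](s_*,y_*)|\ge\e^6\cG\ge1.
\label{big}
\end{equation}
By (\ref{loc}), $s_*+|y_*|\le C_R\log(1/\e)$.

\emph{Step 2: modification of the data.} Put $h=\e^{14}$ and $\ell=\e^{-2}$. We solve (\ref{Ab}) for $t\ge s_*$ with
$$A(s_*)=A_1-p\Big(\frac{y-y_*}\ell\Big)\chi(\ell D)A_1,\qquad A_1=p\Big(\frac{y-y_*}h\Big)A_*(s_*).$$
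For $b(s_*)$ we take the convolution of $1_{\{|y-y_*|>2h\}}b^\circ(s_*)$ with a standard mollifier supported in $[-h,h]$. Both data vanish for $|y-y_*|\le h$, and $|A|\le C_R/\e$.

Let $s_1=s_*+h$. We claim that
\begin{equation}
|A-A_*|\le\min\big(\e,\ \e^\infty e^{(t+|y|)/8}\big)\qquad\mbox{for }t\ge s_1.
\label{AA}
\end{equation}
The Fourier transform of $A_*(s_*)$ is bounded by $C_R|\xi|e^{-\e\xi^2}$. That of $A_1-A_*(s_*)$ is a summable combination of its translates by nonzero multiples of $1/h$. After a time $h$, the heat flow of $A_1-A_*(s_*)$ is therefore $O(\e^\infty)$. The other correction is bounded by $C\|A_1\|_{L^1}/\ell\le C_R\e^{3/2}$ and vanishes for $|y-y_*|\le\ell$. Its heat flow is thus also bounded by $2e^{-\ell/8}e^{t/64}\cosh((y-y_*)/8)$. This proves (\ref{AA}).

On $[s_*,s_1]$ the potentials change $b$ and $b^\circ$ by a relative amount $C_Rh/\e$. The hole and the mollification have size $h$, while the heat kernel at time $h$ has width $\sqrt h$. Hence
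$$|b(s_1)-b^\circ(s_1)|\le C\sqrt h\,e^{s_1/4-|y|/2}.$$
Let $\tilde b$ be the evolution of $b(s_1)$ with the potential $A_*$. By linearity and the definition of $\cG$,
$$|\Psi[A_*,\tilde b]-\Psi[A_*,b^\circ]|\le C\sqrt h\,\cG\qquad\mbox{for }t\ge s_1.$$
By (\ref{AA}), $|b-\tilde b|\le\e^\infty e^{t/2}$. Together with (\ref{loc}), this shows that $\Psi[A,b]-\Psi[A_*,\tilde b]$ solves (\ref{Psi}) with potential $A$ and with a right-hand side bounded by $\e^\infty e^{-t/2}$. By (\ref{poly}) it is $O(\e^\infty)$ for $t\ge s_1$.

Finally, both $\Psi[A,b]$ and $\Psi[A_*,b^\circ]$ satisfy $|\Psi(s_*)-e^{h\p_y^2}\Psi(s_1)|\le C_Rh\e^{-2}\cG$. Since $\sqrt h=\e^7$, we deduce from (\ref{big}) that
$$|\Psi_2[A,b](s_*,y_*)|\ge\tfrac12\e^6\cG\ge\tfrac12\e^{7-\re\sigma}.$$

\emph{Step 3: the size of the cell.} Translate $(s_*,y_*)$ to the origin and multiply $b$ by $e^{-2s_*}$; this preserves (\ref{Psi}). Multiplying $b$ by a constant of modulus one and using (\ref{gain0}), we arrange that $\Gamma_0(W)\ge\frac12\e^{7-\re\sigma}$.

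The functions $A_1$ and $b(0)$ and their first derivatives are bounded by $\e^{-C}e^{-\e|y|}$. The exponent $C$ is absolute, because $s_*$ and $y_*$ are only logarithmic in $\e$. The spectrum of $A(0)$ lies in $\{|\xi|\ge1/(8\ell)\}$, so (\ref{gev}) gives $|A|+|\p_yA|\le\e^{-C}e^{-c(r/\ell)^{1/2}}$. The same bound holds for $e^{-t}(|b|+|\p_yb|)$, since
$$|b|\le e^{t\p_y^2}|b(0)|,\qquad|\p_yb|\le e^{t\p_y^2}\big(|\p_yb(0)|+t\|\p_yA\|_{L^\infty}|b(0)|\big).$$
As the data vanish for $|y|\le h$, all these quantities are also bounded by $\e^{-C}e^{-ch/r}$. Taking the geometric mean, we see that $W$ is a $K$-cell with $K=\e^{-C}$, where $C$ does not depend on $R$. It remains to choose $R$ such that $\re\sigma\ge CN+10$.\hfill$\Box$

\subsection*{Discretely self-similar solutions}
We now glue the dilates of a cell. The errors are removed by adjusting the initial data, so no spectral information is needed at this stage.

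\begin{proposition}
\label{dss}
There is an absolute constant $C_*$ such that, for every $K$-cell $W$, every $\La\ge K^{C_*}$ and every $O\in O(2)$, the system (\ref{Z}) with $P=0$ has a solution $\bar Z$ satisfying assertion (a) of Theorem \ref{theo2}, with a constant depending on $\La$. Moreover, for $1/\La\le t\le\La$,
\begin{equation}
|\bar Z^\sharp|\le CK(\omega(r)+\La^{-1})\ \mbox{ on }\R^3,\qquad|\bar q|+|(\bar Z-W)^\sharp|\le e^{-\La^c}\ \mbox{ for }|x|\le\La^{3/4}.
\label{close}
\end{equation}
\end{proposition}
{\bf Proof:} We take $C_*\ge8$ and set
$$L=e^\La,\qquad w=(1+|x_h|/L)^{-2},\qquad|z|_*=|q|+|z^\sharp|+|\n z^\sharp|.$$
The set $\Omega=\{\La^{-1/2}\le r<\La^{1/2}\}$ is a fundamental domain for the scaling (\ref{scal}). Note that $w(\La^jx)\le\La^{2|j|}w(x)$.

\emph{An approximate solution.} Let $\vartheta\in C_c^\infty(\R^2)$ be equal to $1$ for $|x_h|\le1$ and to $0$ for $|x_h|\ge2$. Put $\n^\perp=(-\p_2,\p_1,0)$ and
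$$W^L=-\n^\perp\big(\vartheta(x_h/L)\,\p_1B+\vartheta(x_h/2L)\,x_2A\big).$$
This field is divergence free and equals $W$ for $|x_h|\le L$. Its second part equals $Ae_1$ on the support of the first. Hence every term of its residual contains a factor $1/L$:
$$|W^L|_*\le CK\omega w,\qquad|(\p_t-\D)W^L+\dv(W^L\otimes W^L)|\le CK^2L^{-1}\omega w.$$
Let $\cW=\sum_{j\in\mathbb Z}\cD^jW^L$. On $\Omega$ we have $\omega(\La^jr)\le\exp(-\La^{3|j|/16})$ for $j\ne0$. Therefore $\cW$ satisfies the first equation of (\ref{Z}), and its residual $\mathcal R$ in the second equation obeys
\begin{equation}
|\cW-W^L|_*+|\mathcal R|\le e^{-\La^c}w\qquad\mbox{on }\Omega.
\label{res}
\end{equation}

\emph{A right inverse of $\p_t-\cL$.} For a vector field $F$ supported in $\Omega$ let $\|F\|=\sup|F|/w$, and define
\begin{align*}
\cT F(t)&=\int_0^te^{(t-s)\cL}(0,F(s))\,ds,\\
\cC F(t)&=-e^{t\cL}\Big[p(y/\sqrt\La)\int_0^\La\chi(\sqrt\La D)e^{-s\cL}(0,F(s))\,ds\Big].
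\end{align*}
For $\|F\|\le1$ we have
\begin{equation}
\begin{aligned}
&|\cT F|_*\le\La^Cw\,e^{-c/(\sqrt\La\,r)},\qquad|\cC F|_*\le\La^Cw\,e^{-c\sqrt\La/r}&&\mbox{if }r\le\sqrt\La,\\
&|\cT F+\cC F|_*\le\La^Cw\,e^{-c(r/\sqrt\La)^{1/2}}&&\mbox{for all }r.
\end{aligned}
\label{TC}
\end{equation}
The first two bounds follow from the Gaussian bounds, since $F$ vanishes for $r<\La^{-1/2}$ and $\cC F(0)$ vanishes for $|y|\le\sqrt\La$. For the third, we rescale $\sqrt\La$ to $1$, at the cost of a factor $\La^C$. Then $F$ is supported in $\{t\le1,\ |y|\le1\}$. For $t\le2$ the bound follows from the Gaussian bounds and the first line of (\ref{gev}). At $t=1$ the spectrum of $\cT F+\cC F$ lies in $\{|\xi|\ge\frac18\}$, so for $t\ge2$ the second line of (\ref{gev}) applies.

Set $\Xi F=\sum_{j\in\mathbb Z}\cD^j(\cT F+\cC F)$. This function is invariant under $\cD$, and $(\p_t-\cL)\Xi F=(0,F)$ on $\Omega$. Summing (\ref{TC}), we get
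\begin{equation}
\begin{aligned}
|\Xi F|_*&\le\La^Cw\|F\|&&\mbox{on }\Omega,\\
|\Xi F-\cT F|_*&\le e^{-\La^c}w\|F\|&&\mbox{for }\La^{-1/4}\le r\le\La^{1/4}.
\end{aligned}
\label{Xi}
\end{equation}

\emph{The fixed point.} Let $\cV z=1_\Omega\dv(Q'(W^L)z)$. Then $\bar Z=\cW+\Xi F$ is a solution if $(1+\cV\cT)F=\mathcal N(F)$, where
$$\mathcal N(F)=-1_\Omega\Big[\mathcal R+\dv\big(Q(\cW+\Xi F)-Q(\cW)-Q'(W^L)\Xi F\big)\Big]-\cV(\Xi F-\cT F).$$
Outside $\La^{-1/4}\le r\le\La^{1/4}$ we have $|W^L|_*\le e^{-\La^c}$. By (\ref{res}), (\ref{TC}) and (\ref{Xi}), we thus have $\|\mathcal N(0)\|\le e^{-\La^c}$. Moreover, on a ball of radius $\beta\le\La^{-C}$, the Lipschitz constant of $\mathcal N$ is at most $e^{-\La^c}+\La^C\beta$.

The operator $\cV\cT$ is of Volterra type. If $\phi(t)=\sup_x|F(t)|/w$, the decay of $\omega$ gives
$$\sup_x\frac{|\cV\cT F(t)|}w\le\frac{K^C}{(1+t)^2}\int_0^t\frac{\phi(s)}{\sqrt{t-s}}\,ds\le\frac{K^C}{1+t}\Big(\int_0^t\phi^3\Big)^{1/3}.$$
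Gronwall's lemma for $\phi^3$ yields $\|(1+\cV\cT)^{-1}\|\le e^{K^C}$. If $C_*$ is large, the contraction principle therefore gives a solution with $\|F\|\le e^{-\La^c}$.

On $\Omega$ we have $|\bar q|\le e^{-\La^c}$ and $|\bar Z|_*\le CKw$, and the bounds in (a) follow by scaling. Each term of the two series is continuous up to $t=0$, and the convergence is uniform on $\Omega$. This gives the initial trace.

Finally, if $t\ge1/\La$ then $r\ge\La^{-1/2}$. There, $\Xi F$ and the terms of $\cW$ with $j\ge1$ contribute at most $e^{-\La^c}$. The terms with $j\le-1$ contribute at most $CK/\La$, and at most $e^{-\La^c}$ when $r\le2\La^{3/4}$. This proves (\ref{close}).\hfill$\Box$

\medskip
We know that one quantity, the gain, is large, but we have no matching upper bound for $M$. As in the theory of resonances (see for instance \cite{JN}), we shall find an eigenvalue by estimating a trace.

\begin{proposition}
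\label{trace}
Let $M=M_1+M_2$ be a bounded operator on a complex Banach space, where $M_1$ has rank at most $d$ and $\|M_2\|\le1$. If $|\tr M_1|>4d\log(1+\|M_1\|)$, then $M$ has an eigenvalue of modulus at least $2$.
\end{proposition}
{\bf Proof:} The function $g(\tau)=\det(1-\tau M_1(1-\tau M_2)^{-1})$ is holomorphic for $|\tau|<1$. It satisfies $g(0)=1$, $g'(0)=-\tr M_1$, and $|g|\le(1+\|M_1\|)^d$ for $|\tau|\le\frac12$. If $g$ had no zero in this disc, the Borel-Carath\'eodory inequality for $\log g$ would give $|g'(0)|\le4d\log(1+\|M_1\|)$. So $g$ has a zero $\tau$ there, and $1-\tau M=(1-\tau M_1(1-\tau M_2)^{-1})(1-\tau M_2)$ has a nontrivial kernel.\hfill$\Box$

\subsection{End of the proof of Theorem \ref{theo2}}
We shall prove the following criterion.
\begin{quote}
\emph{There is an absolute constant $C_0$ such that, if a $K$-cell satisfies $|\Gamma_\theta(W)|\ge K^{C_0}$, then for some $\La$ and $O$ the solution of Proposition \ref{dss} satisfies (b).}
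\end{quote}
Proposition \ref{cell} provides a cell with $|\Gamma_0(W)|\ge2K^{C_0}$, and $\Gamma_\theta(W)$ is continuous in $\theta$. Theorem \ref{theo2} therefore follows from the criterion.

Let $n$ be the integer part of a large fixed power of $K$, and let $\La\ge\La_0=n^4\ge K^{C_*}$. In the first two steps below, the constants $c,C$ do not depend on that power. We regard $M$ as an operator on $X_{\sqrt\La}\subset X_0$. This is possible because $\cD$ maps $X_{1/\sqrt\La}$ into $X_{\sqrt\La}$ with norm at most $\La$.

\subsubsection*{Reduction to one cell}
Let $S^\flat$ be the propagator of (\ref{lin}) around $1_{[1/n,n]}(t)W$. It does not depend on $\La$ or $O$. We claim that
\begin{equation}
\|(S-S^\flat)(\La,1/\La)z\|_{1/\sqrt\La}\le\La^Ce^{K^C}e^{-n^c}\|z\|_{\sqrt\La}.
\label{red}
\end{equation}
By (\ref{close}), Proposition \ref{rough} applies to $S$ and $S^\flat$ with $\tau=\La$. Let $\|z\|_{\sqrt\La}=1$ and $z^\flat(t)=S^\flat(t,1/\La)z$, so that $\|z^\flat\|_{2/\sqrt\La}\le\La^Ce^{K^C}$. It suffices to bound
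$$e^{|x|/\sqrt\La}\big[Q'(\bar Z)-Q'(W)+1_{\{t>n\}}Q'(W)+1_{\{t<1/n\}}Q'(W)\big]z^\flat.$$
For the difference $Q'(\bar Z)-Q'(W)$ we use (\ref{close}) when $|x|\le\La^{3/4}$, and the spare factor $e^{-|x|/\sqrt\La}$ otherwise. For $t>n$ we have $|W|\le e^{-n^c}$. For $t<1/n$ the evolution of $z^\flat$ is free, so $\|z^\flat\|_{\sqrt n}\le C$. In that range $e^{-\sqrt n|x|/2}|W|\le e^{-n^c}$, as one sees by separating $|y|\ge n^{-1/4}$ and $|y|\le n^{-1/4}$. This proves (\ref{red}).

\subsubsection*{Reduction to a matrix}
Let $\mathcal J$ be the space of four-component distributions supported at the origin and of order at most $n$. For $z\in X_{1/\sqrt s}$, let $J_sz\in\mathcal J$ be the distribution whose Fourier transform is the Taylor polynomial of degree $n$ of $e^{-s\cL(\xi)}\hat z(\xi)$ at $\xi=0$. Then $J_se^{s\cL}$ is the identity on $\mathcal J$. For $(s,t)=(1/\La,1/n)$ and for $(s,t)=(n,\La)$ we have
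\begin{equation}
\|e^{(t-s)\cL}z-e^{t\cL}J_sz\|_{1/\sqrt t}\le\La^C(Cns/t)^{n/2}\|z\|_{1/\sqrt s}\le\La^Ce^{-n}\|z\|_{1/\sqrt s}.
\label{mult}
\end{equation}
To see this, normalize $\|z\|_{1/\sqrt s}=1$. By (\ref{symb}) and scaling, $e^{-s\cL}\hat z$ is holomorphic and bounded by $\La^Ce^{Cs|\xi|^2}$ for $|\im\xi|\le1/(2\sqrt s)$. By Cauchy's inequalities, its Taylor remainder is bounded there by $\La^C(C\sqrt s|\xi|)^ne^{Cs|\xi|^2}$. Multiply the remainder by $e^{t\cL(\xi)}$ and move the Fourier integral to $\im\xi=x/(|x|\sqrt t)$. This produces the factor $e^{-|x|/\sqrt t}$, and the remaining Gaussian integral gives (\ref{mult}).

Define
$$\cS=J_n\,S^\flat(n,1/n)\,e^{\cL/n}:\mathcal J\to\mathcal J,\qquad M_1=\cD e^{\La\cL}\cS J_{1/\La}=e^{\cL/\La}\cD\cS J_{1/\La}.$$
The matrix $\cS$ does not depend on $\La$ or $O$, and $\tr M_1=\tr(\cD\cS)$. We have
$$S^\flat(\La,1/\La)=e^{(\La-n)\cL}\,S^\flat(n,1/n)\,e^{(1/n-1/\La)\cL}.$$
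Apply (\ref{mult}) to the two outer factors, and combine the result with (\ref{red}). We now fix the power that defines $n$, so that $e^{-n^c}$ compensates for $e^{K^C}$. For some absolute integer $C_1\ge2$ we obtain
$$\|M-M_1\|\le\La^{C_1},\qquad\|M_1\|\le\La^Ce^{K^C},\qquad\operatorname{rank}M_1\le4(n+1)^3.$$
We may also assume that this power is so large that $16(n+1)^3\log(1+\|M_1\|)<\La$ for all $\La\ge n^4$. Proposition \ref{trace}, applied to $\La^{-C_1}M$, shows that (b) holds as soon as
\begin{equation}
|\tr(\cD\cS)|\ge\La^{C_1+1}.
\label{goal}
\end{equation}

\subsubsection*{Choice of $O$ and $\La$}
Write $\mathcal J=\bigoplus_{k=2}^{n+3}\mathcal J_k$, where $\mathcal J_k$ is spanned by the derivatives of $\delta_0$ of order $k-3$ in the component $q$, and of order $k-2$ in the components of $m$. On $\mathcal J_k$ we have $\cD=\La^{-k}U_O$, where $U_O$ is the action of $O$. If $\cS_k$ denote the diagonal blocks of $\cS$, then
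$$\tr(\cD\cS)=\sum_k\La^{-k}\tr(U_O\cS_k).$$

We give $\mathcal J_3$ the scalar product for which $(\delta_0,0)$ and the vectors $(0,\p_j\delta_0\,e_i)$ are orthonormal. This space contains $\mathbf d$ and $\mathbf d'=(0,\ \p_2\delta_0\,e_1+\p_1\delta_0\,e_2)$. The momentum part of $e^{-n\cL(\xi)}\hat z$ is $\hat m+O(|\xi|^2)$. Hence
$$\langle\cS_3\mathbf d,\mathbf d'\rangle=-\int(x_2m_1+x_1m_2)\,dx,\qquad(q,m)=S^\flat(n,1/n)e^{\cL/n}\mathbf d.$$
Compare this with (\ref{gain}). By (\ref{flat}) and Proposition \ref{rough}, removing $W$ for $t<1/n$ changes the moment at time $n$ by at most $n^Ce^{K^C}e^{-n^c}$. The part $t>n$ of the integral in (\ref{gain}) has the same bound. Thus $|\langle\cS_3\mathbf d,\mathbf d'\rangle|\ge|\Gamma_\theta(W)|-1$.

The rotation of angle $\phi$ acts on the plane spanned by $\mathbf d$ and $\mathbf d'$ with angular frequency $2$. On the orthogonal complement it acts with frequencies $0$ and $1$ only. The projector onto the plane is therefore $\pi^{-1}\int_0^{2\pi}\cos(2\phi)U_\phi\,d\phi$. Moreover $O(2)$ induces every isometry of this plane, and the map $\mathbf d'\mapsto\mathbf d$, $\mathbf d\mapsto0$ is the mean of two such isometries.

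It follows that the rank one operator $\frac12\langle\cdot,\mathbf d'\rangle\mathbf d$ is an integral of the $U_O$ against a measure of total variation at most $2$. Composing with $\cS_3$ and taking traces, we find $O\in O(2)$ such that
$$|\tr(U_O\cS_3)|\ge|\Gamma_\theta(W)|/8.$$

For this $O$, consider the polynomial $g(\tau)=\tau^{C_1+1}\sum_k\tau^k\tr(U_O\cS_k)$, whose degree is at most $2n$. Markov's inequality states that a polynomial of degree $d$ on an interval of length $\ell$ satisfies $\max|g'|\le2d^2\ell^{-1}\max|g|$. Applying it $C_1+4$ times on $[0,1/\La_0]$, we obtain
$$|\Gamma_\theta(W)|/8\le|g^{(C_1+4)}(0)|\le(8n^2\La_0)^{C_1+4}\max_{[0,1/\La_0]}|g|.$$
The factor on the right is bounded by a fixed power of $K$. If $C_0$ is large enough, there is therefore $\tau\in[0,1/\La_0]$ with $|g(\tau)|\ge1$, and $\tau\ne0$ because $g(0)=0$. Then $\La=1/\tau$ satisfies (\ref{goal}). This proves the criterion, and with it Theorem \ref{theo2}.\hfill$\Box$

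\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier-Stokes equations, \textit{Ann. of Math.} 196 (2022), 415--455.
\bibitem{AHS} P. Antonelli, L. E. Hientzsch and S. Spirito, Global existence of finite energy weak solutions to the quantum Navier-Stokes equations with non-trivial far-field behavior, arXiv:2001.01652.
\bibitem{AS} P. Antonelli and S. Spirito, Global existence of finite energy weak solutions of quantum Navier-Stokes equations, \textit{Arch. Ration. Mech. Anal.} 225 (2017), 1161--1199.
\bibitem{BN} A. Bressan and T. Nguyen, Non-existence and non-uniqueness for multidimensional sticky particle systems, arXiv:1312.1636.
\bibitem{CIJP} M. Cadiot, A. D. Ionescu, H. Jia and S. Palasek, On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier-Stokes equations, II, arXiv:2611.27984.
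\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data, arXiv:2503.14699.
\bibitem{DD} R. Danchin and B. Desjardins, Existence of solutions for compressible fluid models of Korteweg type, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001), 97--133.
\bibitem{DS} J. E. Dunn and J. Serrin, On the thermomechanics of interstitial working, \textit{Arch. Ration. Mech. Anal.} 88 (1985), 95--133.
\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, $L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness, \textit{Russian Math. Surveys} 58 (2003), 211--250.
\bibitem{GY} R. J. George, C. Yang, P. Song, T. Y. Hou and A. Anandkumar, Formalizing Leray-Hopf nonuniqueness for the unforced Navier-Stokes equations, arXiv:2612.04720.
\bibitem{GD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl equation, \textit{J. Amer. Math. Soc.} 23 (2010), 591--609.
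\bibitem{GHL} Y. Gu, X. Huang and M. Lei, Large data global strong solutions to the quantum Navier-Stokes equations with degenerate viscosity, arXiv:2610.36480.
\bibitem{Ha} B. Haspot, Strong solution for Korteweg system in $\mathrm{bmo}^{-1}(\R^N)$ with initial density in $L^\infty$, arXiv:1901.03139.
\bibitem{HL} H. Hattori and D. Li, The existence of global solutions to a fluid dynamic model for materials for Korteweg type, \textit{J. Partial Differential Equations} 9 (1996), 323--342.
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations, arXiv:2611.06117.
\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation, arXiv:2509.25116.
\bibitem{HGL} X. Huang, Y. Gu and M. Lei, Global strong solutions with large initial data for the Cauchy problem of the multi-dimensional compressible Navier-Stokes-Korteweg system, arXiv:2602.10700.
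\bibitem{HMZ} X. Huang, W. Meng and X. Zhang, Global regularity of the multi-dimensional compressible Navier-Stokes-Korteweg system with large initial data, arXiv:2602.00455.
\bibitem{JN} D. Jakobson and F. Naud, Lower bounds for resonances of infinite-area Riemann surfaces, \textit{Anal. PDE} 3 (2010), 207--225.
\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?, \textit{J. Funct. Anal.} 268 (2015), 3734--3766.
\bibitem{Ju} A. J\"ungel, Global weak solutions to compressible Navier-Stokes equations for quantum fluids, \textit{SIAM J. Math. Anal.} 42 (2010), 1025--1045.
\bibitem{KT} H. Koch and D. Tataru, Well-posedness for the Navier-Stokes equations, \textit{Adv. Math.} 157 (2001), 22--35.
\bibitem{LV} I. Lacroix-Violet and A. Vasseur, Global weak solutions to the compressible quantum Navier-Stokes equation and its semi-classical limit, \textit{J. Math. Pures Appl.} 114 (2018), 191--210.
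\bibitem{LQZZ} Y. Li, P. Qu, Z. Zeng and D. Zhang, Non-uniqueness for the hypo-viscous compressible Navier-Stokes equations, arXiv:2212.05844.
\bibitem{MS} L. D. Meshalkin and Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, \textit{J. Appl. Math. Mech.} 25 (1961), 1700--1705.
\bibitem{Pa} S. Palasek, Non-uniqueness in the Leray-Hopf class for a dyadic Navier-Stokes model, arXiv:2407.06179.
\bibitem{Rest} Non-uniqueness from the rest state for the compressible Navier-Stokes equations with classical viscosity, preprint, arXiv:2612.10536.
\end{thebibliography}
\end{document}
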